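# Galois groups with cyclic and alternating composition factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group whose composition factors are cyclic or alternating, none of them being $A_3$ or $A_6$. We prove that $G$ is a Galois group over every number field, and we solve the Grunwald problem for $G$ outside a finite set of places. No splitting assumption is made on the extensions from which $G$ is built. We also prove that every extension of a product of symmetric groups by an arbitrary solvable group is a Galois group over every number field. The proofs combine descent and the fibration method with Mestre's pencils of polynomials.

## 1. Introduction

We write $\Gamma_F$ for the absolute Galois group of a field $F$. Homomorphisms from profinite groups are continuous. In an "extension of $H$ by $R$", the normal subgroup is $R$.

Colliot-Thélène's conjecture on rational points, applied to $\mathrm{SL}_d/G$, predicts that every finite group $G$ is a Galois group over every number field $k$. It also predicts that one can prescribe finitely many completions of the extension, away from a finite set of bad places. This is the Grunwald problem [DLN]. Harpaz and Wittenberg [HW20, HW24] developed descent under finite groups to attack these questions.

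### Previous results

- **Solvable groups.** They are Galois groups by Shafarevich's theorem [NSW, IX.6]. The Grunwald problem was solved, up to the Brauer–Manin obstruction, by Harpaz and Wittenberg for supersolvable groups and recently by Demeio [De] for all solvable groups. Demeio's theorem also solves split embedding problems with solvable kernel.
- **Alternating groups.** They are Galois groups by Hilbert's theorem. Matzat's theory of GAR realizations [MM, Ch. IV] solves embedding problems whose kernel has all its composition factors among the $A_n$ with $n\ge5$, $n\neq6$. Boughattas and Neftin [BN] treat the Grunwald problem for certain non-solvable kernels, such as powers of $A_5$. A solution of Noether's problem for $A_n$, which implies the Grunwald property for $A_n$ itself, is given in [NP].
- **Non-split extensions of $A_n$ and $S_n$.** Central extensions were realized by Mestre [Me], Sonn [So] and others; see [MM, Ch. IV]. Neukirch [Ne] proved a local–global principle for solvable kernels whose order is prime to the number of roots of unity. This excludes all kernels of even order.

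These results do not combine to handle groups with both kinds of composition factors. The difficulty is a non-split abelian layer below a non-abelian one, since the resulting embedding problem can be obstructed at every ramified prime. To my knowledge, it was not known that every extension of $A_n$ or $S_n$ by a $2$-group is a Galois group over $\mathbb Q$.

### New results

**Definition 1.1.** Let $N$ be a normal subgroup of a finite group $G$. The pair $(G,N)$ is *admissible* if there is a series $N=N_0\supset N_1\supset\dots\supset N_l=1$ of normal subgroups of $G$ with the following properties.

1. Each factor $N_i/N_{i+1}$ is either abelian or *alternating*. The latter means that it is isomorphic to $A_n^m$ with $n\ge5$, and that $G$ acts on it through $S_n\wr S_m$.
2. Each abelian factor $N_i/N_{i+1}$ lying below an alternating factor either has order prime to $3$ or has a complement in $G/N_{i+1}$.

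The group $G$ is *admissible* if $(G,G)$ is.

The condition on the action is automatic when $n\ne6$. The pair $(G,N)$ is always admissible when $N$ is solvable.

**Theorem A.** *Let $G$ be an admissible group and $k$ a number field. There is a finite set $T$ of places of $k$ with the following property. Let $S$ be a finite set of finite places, and let $\varphi_v:\Gamma_{k_v}\to G$, for $v\in S$, be homomorphisms that are trivial for $v\in S\cap T$. Then there is a surjective homomorphism $\Gamma_k\to G$ whose restriction to $\Gamma_{k_v}$ is conjugate to $\varphi_v$ for all $v\in S$.*

In particular, $\mathrm{SL}_d/G$ satisfies weak approximation outside a finite set of places; see [DLN, Prop. 2.4].

**Theorem B.** *Let $(G,N)$ be an admissible pair such that $G/N$ is a direct product of symmetric groups. Then $G$ is a Galois group over every number field. One can require any given finite set of finite places to split completely.*

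**Corollary C.** *The following groups are Galois groups over every number field:*

1. *every finite group whose composition factors are cyclic or alternating, provided that $A_6$ is not among them and that $\mathbb Z/3$ is not a composition factor of the last term of the derived series;*
2. *every extension of $A_n$, for any $n\geq 5$, by a solvable group of order prime to $3$;*
3. *every extension of $S_n$, for any $n$, by any solvable group.*

*One can require any given finite set of places, finite or infinite, to split completely. In cases 1 and 2 the Grunwald problem has a positive answer outside a finite set of places.*

For example, this realizes all finite quotients of the universal Frattini cover of $S_n$, and of the universal $p$-Frattini cover of $A_n$ for every $p\neq3$. The latter are the groups in Fried's modular towers for $A_n$ [Fr].

**Scope.** The proofs use the main theorem of Demeio's preprint [De], through Theorem 2.2 below. All other inputs are published. The set $T$ is not explicit, and I do not prove the full conjecture of Colliot-Thélène for $\mathrm{SL}_d/G$. I have not been able to remove the conditions in Definition 1.1 on the prime $3$ and on the exceptional automorphisms of $A_6$.

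### Method

We replace $\mathrm{SL}_d/G$ by a smaller family of $G$-torsors, built one layer at a time.

At an abelian layer we take all lifts of the current torsor, and descent handles this step. At an alternating layer we first lift through a Sylow $2$-subgroup. We then deform the lift along a chain of Mestre pencils, whose inertia has order $3$. Mestre used this property to show that one central obstruction of order $2$ is constant along the pencil. We show that it makes the whole remaining construction have split fibres in codimension one, so that Harari's fibration theorem applies. A degeneration argument shows that the family still contains every local torsor at every odd place.

For Theorem B we start from a family of $S_n$-covers of the line with rational branch points. There Matthiesen's theorem makes splitness unnecessary.

## 2. Fibration and descent

Let $k$ be a number field. Varieties are quasi-projective. A *rationally connected* variety is a smooth, geometrically irreducible variety whose smooth compactifications are geometrically rationally connected. By [GHS], the source of a smooth surjective morphism with rationally connected base and geometric fibres is rationally connected.

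For rationally connected $X$ over $k$, let $X(k_\Omega)^{\rm Br}$ be the subset of $X(k_\Omega)=\prod_vX(k_v)$ orthogonal to the unramified Brauer group. That group is finite modulo constants, which gives the following standard facts [Wi, Remarks 2.4].

**(2.1)** The set $X(k_\Omega)^{\rm Br}$ is open. There is a finite set $T$ of places such that membership in $X(k_\Omega)^{\rm Br}$ depends only on the components at the places of $T$.

From now on, to *approximate* a point of $X(k_\Omega)$ means to do so arbitrarily closely at any given finite set of **finite** places.

We say that $X$ satisfies **(BM)** if every point of $X(k_\Omega)^{\rm Br}$ can be approximated by points of $X(k)$. A family of morphisms $Y_\lambda\to X$ between rationally connected varieties is *dense* if every point of $X(k_\Omega)^{\rm Br}$ can be approximated by images of points of the sets $Y_\lambda(k_\Omega)^{\rm Br}$. If all members of a dense family satisfy (BM), then so does $X$.

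A scheme over a field is *split* if it has a non-empty geometrically integral open subscheme.

**Theorem 2.1 (fibration).** *Let $Z$ be a smooth irreducible variety and $f:Z\to B$ a proper morphism. Assume that $f$ is smooth with rationally connected fibres over a dense open set $U'\subset B$, and that one of the following holds:*

- *(a) $B=\mathbb A^e_k$, and the fibres above all points of codimension one are split;*
- *(b) $k=\mathbb Q$, $B=\mathbb P^1$, and all non-split fibres lie above rational points.*

*Then the fibres $Z_u$, for $u\in U'(k)$, form a dense family.*

Case (a) is due to Harari [Ha], and is stated in this form in [HW24, Thm. 3.6]. Case (b) is the fibration theorem of Harpaz and Wittenberg [HW16, §9] combined with Matthiesen's theorem [Mat]. It is the statement from which [HW16, Thm. 1.6] is deduced.

A *finite descent type* on $X$ is a connected finite étale cover $\bar Y\to X_{\bar k}$ that is Galois over $X$. A *torsor of type $\bar Y$* is a $k$-form $Y\to X$ of this cover. Isomorphism classes of such torsors correspond to conjugacy classes of sections of $\mathrm{Aut}(\bar Y/X)\to\Gamma_k$ [HW24, Prop. 2.3].

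**Theorem 2.2 (abelian descent; Harpaz–Wittenberg, Demeio).** *Let $\bar Y$ be a rationally connected finite descent type on $X$, with $\mathrm{Aut}(\bar Y/X_{\bar k})$ abelian. Then the torsors of type $\bar Y$ form a dense family.*

This is the abelian case of solvable descent [De, §3]. More precisely, [HW24, §3.2] reduces it, for any abelian group, to the density of the family of rational fibres of a certain morphism to a quasi-trivial torus. That morphism is smooth, has rationally connected fibres, and is equivariant under a torus that surjects onto the base. For such morphisms the density is [De, Thm. 1.4].

We will verify splitness by constructing points over suitable fields. Let $\mathfrak p$ be a point of codimension one of $\mathbb A^e_k$, and identify its completed local ring with $k(\mathfrak p)[[\pi]]$. Choose a regular extension $\kappa/k(\mathfrak p)$ with $\mathrm{cd}(\Gamma_\kappa)\le1$; this is possible by [FJ, Prop. 13.4.6 and Thm. 11.6.2]. Put
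$$F_{\mathfrak p}=\kappa((\pi)).$$
This field contains $k(\mathbb A^e)$, so every dense open subset of $\mathbb A^e$ has a tautological $F_{\mathfrak p}$-point.

**Proposition 2.3.** *Let $U\subset\mathbb A^e_k$ be dense and open, and let $X\to U$ be smooth and surjective with rationally connected geometric fibres. Assume one of the following:*

- *(a) for every codimension one point $\mathfrak p$ of $\mathbb A^e$ outside $U$, the tautological point of $U(F_{\mathfrak p})$ lifts to $X$;*
- *(b) $k=\mathbb Q$, $e=1$, and $\mathbb A^1\setminus U$ consists of rational points.*

*Then the fibres $X_u$, for $u\in U(k)$, form a dense family.*

*Proof.* Embed $X$ as a dense open subset of a smooth variety $Z$ that is proper over $\mathbb A^e$ in case (a), and over $\mathbb P^1$ in case (b). The fibres of $Z$ above $U$ are split, since they contain those of $X$ as open subschemes.

In case (a), let $\mathfrak p\notin U$. The given $F_{\mathfrak p}$-point extends to a $\kappa[[\pi]]$-point of $Z$. Let $z\in Z_{\mathfrak p}$ be the image of its closed point. A uniformizer at $\mathfrak p$ pulls back to a uniformizer of $\kappa[[\pi]]$, so it does not lie in $\mathfrak m_z^2$. Hence $Z_{\mathfrak p}$ is regular, and therefore smooth, at $z$. The component of its smooth locus through $z$ has a $\kappa$-point. Since $k(\mathfrak p)$ is algebraically closed in $\kappa$, this component is geometrically irreducible. So $Z_{\mathfrak p}$ is split.

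In both cases Theorem 2.1 now applies, with a sufficiently small $U'\subset U$. For $u\in U'(k)$, the set $X_u(k_\Omega)^{\rm Br}$ is dense in $Z_u(k_\Omega)^{\rm Br}$, by (2.1) and the implicit function theorem. ∎

## 3. Mestre's pencils

All fields in this section have characteristic $0$. The pencils of §3.1 and the passage to even degree in §3.2 are due to Mestre [Me]. We give the details because we need a normalization that works in families.

### 3.1. The pencil

Let $\nu$ be odd, and let $a=(a_1,\dots,a_\nu)$ have distinct entries. Let $C(a)$ be the antisymmetric matrix with off-diagonal entries $1/(a_i-a_j)$. Its kernel is non-zero because $\nu$ is odd.

Call $a$ *nondegenerate* if no non-zero vector in $\ker C(a)$ has coordinate sum $0$. This is an open condition. When it holds, there is a unique vector $r=r(a)$ with
$$C(a)\,r=0,\qquad \sum r_i=1 .$$
It is a regular function of $a$, equivariant under permutations. Define polynomials $P,Q,R$ by
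$$P=\prod(x-a_i),\qquad \frac QP=\sum\frac{r_i^2}{x-a_i},\qquad \frac RP=\sum\frac{r_i}{x-a_i}.$$
The residue of $(R/P)^2$ at $a_i$ is $2r_i\,(C(a)r)_i=0$. Therefore $(R/P)^2=-(Q/P)'$, that is,
$$P'Q-PQ'=R^2. \tag{3.1}$$
The polynomial $R$ is monic of degree $\nu-1$, and by (3.1) so is $Q$. Put $P_t=P-tQ$.

Call $a$ *general* if it is nondegenerate, all $r_i$ are non-zero, and $R$ is separable. This is again an open condition.

**Lemma 3.1.** *General tuples exist. If $a$ is general, then:*

1. *$P$ and $Q$ are coprime, and all ramification indices of $P/Q:\mathbb P^1\to\mathbb P^1$ are $1$ or $3$;*
2. *$\operatorname{disc}(P_t)=\delta(t)^2\operatorname{disc}(P)$ for a unique polynomial $\delta$ with $\delta(0)=1$, and the coefficients of $\delta$ are regular symmetric functions of $a$;*
3. *if $P_t$ is separable and its tuple of roots is nondegenerate, then that tuple is general and has the same $Q$ and $R$.*

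*Proof.* Existence is trivial for $\nu=1$. Let $\nu\ge3$. A polynomial $R$ of degree $<\nu$ corresponds to a vector of $\ker C(a)$ exactly when $R/P$ has zero constant term at each $a_i$. This says that $P''R=2P'R'$ at each $a_i$.

Take $P=x^\nu-x$. The conditions at the non-zero roots say that $x^{\nu-1}-1$ divides $\nu R-2xR'$. As $\nu$ is odd, this forces $R$ to be a scalar multiple of $\nu x^{\nu-1}+\nu-2$. This polynomial has degree $\nu-1$, is separable, and is prime to $P$. So the roots of $P$ form a general tuple.

(1) Coprimality follows from $r_i\ne0$. The map $P/Q$ is unramified at $\infty$, and by (3.1) its ramification divisor is the zero divisor of $R^2$.

(2) The affine curve $P(x)=tQ(x)$ is smooth. The order of $\operatorname{disc}(P_t)$ at a point $t_0$ is therefore the sum of the numbers $e-1$, where $e$ runs through the ramification indices above $t_0$. This sum is even, so $\delta$ exists. Its coefficients are given by the power series expansion of the square root.

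(3) We have $P_t'Q-P_tQ'=R^2$. It follows that $R$ is prime to $P_t$ and that $(R/P_t)^2$ has no residues. So the residues of $R/P_t$ are non-zero, have sum $1$, and form a kernel vector. Thus $R$ is unchanged. So is $Q$, because $Q/P_t$ is the primitive of $-(R/P_t)^2$ that vanishes at infinity. ∎

### 3.2. Moves

Let $E$ be an étale algebra of degree $n$ over a field $F$. Put $E^+=E$ if $n$ is odd, and $E^+=E\times F$ if $n$ is even. Call $\theta\in E^+$ nondegenerate, or general, if its tuple of conjugates is. Then $P,Q,R\in F[x]$.

For general $\theta$ and $z\in F$, define an algebra $E_{\theta,z}$ of degree $n$ as follows.

- If $n$ is odd, put $t=z$ and $E_{\theta,z}=F[x]/(P_t)$.
- If $n$ is even, let $a_0\in F$ be the last component of $\theta$. Put $u=a_0+z$ and $t=P(u)/Q(u)$, and let $E_{\theta,z}=F[x]/\big(P_t/(x-u)\big)$.

We allow only those $z$ for which $t$ is defined and $P_t$ is separable. This is an open condition. It holds at $z=0$, and $\theta$ identifies $E_{\theta,0}$ with $E$. We say that $E_{\theta,z}$ is obtained from $E$ by a *move*.

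The ratio of the discriminants of the polynomials defining $E_{\theta,z}$ and $E_{\theta,0}$ has a preferred square root, equal to $1$ at $z=0$. It is
$$\delta(t)\quad(n\text{ odd}),\qquad \delta(t)\,P'(a_0)/P_t'(u)\quad(n\text{ even}).$$
This gives an isomorphism of quadratic discriminant algebras
$$\operatorname{Disc}(E_{\theta,z})\cong\operatorname{Disc}(E), \tag{3.2}$$
which is the identity at $z=0$. These constructions make sense over any $\mathbb Q$-scheme and commute with base change.

### 3.3. Moves over local fields

**Proposition 3.2.** *Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ odd. Every étale $F$-algebra $E$ of degree $n$ can be obtained by $n$ moves from an algebra that is split by a Galois extension of $2$-power degree.*

*Proof.* **Step 1: moves are reversible.** Let $E^+$ have odd degree. Suppose that $E'\cong F[x]/(P_t)$ is étale, for some nondegenerate $\theta\in E^+$ and some $t\in F$. We claim that each of $E^+$ and $E'$ is obtained from the other by a move.

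By Krasner's lemma, a small change of $(\theta,t)$ does not change $E'$. Consider the pairs for which $\theta$ is general and $P_t$ is separable with nondegenerate roots. They form a Zariski open set, which is non-empty because it meets $t=0$. So we may assume that $(\theta,t)$ lies in this set. The claim then follows from Lemma 3.1(3), since $P=P_t+tQ$.

For algebras of even degree, a move from $E\times F$ to $E''\times F$ gives a move from $E$ to $E''$. One takes for $u$ the root of $P_t$ that corresponds to the factor $F$.

**Step 2: reduction to splitting one factor.** Suppose that a field factor $K$ of $E$ has a Galois closure whose group $\Gamma$ is not a $2$-group. The wild inertia subgroup of $\Gamma$ has odd order. The quotient by it is metacyclic, hence supersolvable. So $\Gamma$ has a normal subgroup $O\neq1$ of odd order and $2$-power index.

Let $\Gamma'$ be the subgroup fixing $K$. It contains no non-trivial normal subgroup of $\Gamma$, so it does not contain $O$. Hence $K$ has odd degree $d>1$ over the fixed field $K_0$ of $O\Gamma'$.

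Write $E^+=K\times E_1$. We will show that the situation of Step 1 occurs with
$$E'=K_0\times K'\times E_1, \tag{3.3}$$
where $K'$ is an étale $K_0$-algebra of degree $d-1$. This gives a reversible move that increases the number of field factors of $E$. After fewer than $n$ such moves, every factor has a $2$-group as the group of its Galois closure. Reversing the chain and adding moves with $z=0$ then proves the proposition.

**Step 3: the choice of $\theta$.** The subalgebra $B=K_0\times E_1$ of $E^+$ has odd degree over $F$. Choose a general element $b\in B$. By equivariance, the vector $r(b)$ is the tuple of conjugates of a unit $\lambda\in B^\times$. Let $\lambda_0$ be its component in $K_0$.

Choose $y\in K$ general over $K_0$, with polynomials $P_y,Q_y\in K_0[x]$. For all but finitely many $u\in K_0$, the element $t_0=P_y(u)/Q_y(u)$ is non-zero and $P_y-t_0Q_y$ is separable. This polynomial has the root $u$. Multiplying $y$ by $c\in K_0^\times$ has the effect of multiplying $u$ and $t_0$ by $c$. So we may assume that $t_0=\lambda_0^2$. Then
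$$K_0[x]/(P_y-\lambda_0^2Q_y)\cong K_0\times K'. \tag{3.4}$$

Extend $y$ by $0$ on $E_1$, and put $\theta_\varepsilon=b+\varepsilon y$ for small $\varepsilon\in F^\times$.

Group the $F$-homomorphisms $i:E^+\to\bar F$ into blocks $J$ according to their restrictions to $B$. The blocks have size $d$ or $1$. The conjugates of $\theta_\varepsilon$ are
$$a_i=b_J+\varepsilon y_i\qquad(i\in J).$$
Let $C_J$, $(\rho_i)_{i\in J}$, $P_J$ and $Q_J$ be the matrix, the normalized kernel vector and the polynomials of the tuple $(y_i)_{i\in J}$.

**Step 4: the limit of the kernel.** We claim that $\theta_\varepsilon$ is nondegenerate for small $\varepsilon$, and that
$$r_i(\theta_\varepsilon)\longrightarrow\lambda_J\,\rho_i\qquad(i\in J,\ \varepsilon\to0). \tag{3.5}$$

Work over a finite extension of $F$ that splits $E^+$, so that the unit sphere for the sup norm is compact. Let $r^*$ be a limit of vectors $r\in\ker C(a)$ of norm $1$, along a sequence $\varepsilon\to0$. Write $r_J=(r_i)_{i\in J}$. The kernel equations are
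$$\varepsilon^{-1}(C_Jr_J)_i+\sum_{j\notin J}\frac{r_j}{a_i-a_j}=0\qquad(i\in J).$$
Multiplying by $\varepsilon$ and passing to the limit gives $C_Jr_J^*=0$. Hence there are scalars $\mu_J$ with $r_i^*=\mu_J\rho_i$ for $i\in J$.

Now multiply the $i$-th equation by $\rho_i$ instead, and sum over $i\in J$. The first term disappears because $C_J$ is antisymmetric. In the limit we get
$$\sum_{J'\ne J}\frac{\mu_{J'}}{b_J-b_{J'}}=0 .$$
So $(\mu_J)$ is a multiple of $(\lambda_J)$. Every limit $r^*$ is thus a non-zero multiple of the vector $(\lambda_J\rho_i)$, whose coordinate sum is $1$. Both claims follow by compactness.

**Step 5: the fibre at $t=\varepsilon$.** Let $P,Q$ be the polynomials of $\theta_\varepsilon$. We have
$$P_\varepsilon=P\cdot\Big(1-\varepsilon\sum_i \frac{r_i^2}{x-a_i}\Big).$$
By (3.5), for each block $J$ there is coefficientwise convergence of polynomials in $w$:
$$\varepsilon^{-|J|}P_\varepsilon(b_J+\varepsilon w)\longrightarrow\Big(\prod_{J'\neq J}(b_J-b_{J'})^{|J'|}\Big)\big(P_J(w)-\lambda_J^2Q_J(w)\big).$$
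The limit is separable of degree $|J|$. By Hensel's lemma, for small $\varepsilon$ each root $w$ of the limit is close to a unique root $w(\varepsilon)$ of the left side.

The elements $b_J+\varepsilon w(\varepsilon)$ are distinct, and there are $\deg E^+$ of them. So they are all the roots of $P_\varepsilon$. By uniqueness, the bijection $(J,w)\mapsto b_J+\varepsilon w(\varepsilon)$ is $\Gamma_F$-equivariant. By (3.4), the $\Gamma_F$-set of pairs $(J,w)$ corresponds to the algebra (3.3). Hence $F[x]/(P_\varepsilon)$ is that algebra. ∎

## 4. Towers

### 4.1. Moving a torsor

Put $W=S_n\wr S_m$ and $\overline W=W/A_n^m=S_2\wr S_m$. A $W$-torsor amounts to an étale algebra $L$ of degree $m$ over the base, together with an étale $L$-algebra $E$ of degree $n$. The induced $\overline W$-torsor is given by $L$ and $\operatorname{Disc}(E/L)$.

Let $H$ be a finite group with a normal subgroup $M=A_n^m$, $n\geq5$, on which it acts through $W$. Then
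$$H=W\times_{\overline W}(H/M).$$
An $H$-torsor therefore consists of an $H/M$-torsor, a pair $(L,E)$, and an isomorphism between the two induced $\overline W$-torsors.

Let $\theta\in E^+$ be general over $L$, and let $z\in L$ be allowed. Replacing $E$ by $E_{\theta,z}$ and using (3.2) gives a new $H$-torsor, which we call the *moved torsor*. It induces the same $H/M$-torsor as the original one. For $z=0$ it is the original torsor.

### 4.2. Definition and geometry

A *tower* is a sequence of algebraic stacks $\mathcal X_s\to\dots\to\mathcal X_0$ over $k$, where $\mathcal X_j$ carries a torsor $\tau_j$ under a finite group $H_j$. We require that $\mathcal X_0$ be a smooth variety, and that each step from $j$ to $j+1$ be of one of the following four types.

1. **Lifting.** There is a surjection $H_{j+1}\to H_j$ with abelian kernel, and $\mathcal X_{j+1}=\mathcal X_j\times_{BH_j}BH_{j+1}$. Thus $\mathcal X_{j+1}$ classifies lifts of $\tau_j$, and $\tau_{j+1}$ is the universal lift.
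2. **Enlarging.** We have $\mathcal X_{j+1}=\mathcal X_j$, and $\tau_{j+1}$ is induced from $\tau_j$ along an inclusion $H_j\subset H_{j+1}$.
3. **Choosing.** The group $H_{j+1}=H_j$ is as in §4.1, and $\mathcal X_{j+1}\to\mathcal X_j$ classifies general elements $\theta\in E^+$. The torsor is unchanged.
4. **Moving.** This step directly follows a choosing step and keeps the same group. The morphism $\mathcal X_{j+1}\to\mathcal X_j$ classifies allowed elements $z\in L$, and $\tau_{j+1}$ is the moved torsor.

In types 3 and 4, $\mathcal X_{j+1}$ is open in a vector bundle over $\mathcal X_j$ and meets every fibre.

The tower is *admissible* if, in each lifting step that comes later than some choosing step, the map $H_{j+1}\to H_j$ either has kernel of order prime to $3$ or has a section.

Each $\mathcal X_j$ has the form $[V/\Delta]$, with $V$ a smooth variety and $\Delta$ a finite group. This form is clearly preserved by steps of types 2–4. For a lifting step, first replace $V$ by the total space of $\tau_j$ over $V$, so that $\mathcal X_j=[V/(\Delta\times H_j)]$. Then $\mathcal X_{j+1}=[V/(\Delta\times H_{j+1})]$.

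Write $\mathcal X_s=[V/\Delta]$, embed $\Delta$ in some $\mathrm{SL}_d(k)$, and put
$$X=(V\times\mathrm{SL}_d)/\Delta .$$
This is a smooth variety and an $\mathrm{SL}_d$-torsor over $\mathcal X_s$. It carries the pullback of $\tau_s$. We call it the *total space* of the tower. Since $H^1(F,\mathrm{SL}_d)$ is trivial, every point of $\mathcal X_s$ over a field $F$ lifts to $X$.

For a field $F\supset k$ and a point $\xi\in\mathcal X_j(F)$, put
$$X_\xi=X\times_{\mathcal X_j}\operatorname{Spec}F.$$
This is a smooth $F$-variety, because $X\to\mathcal X_j$ is smooth and $\mathcal X_j$ has finite diagonal.

**Lemma 4.1.**

1. *Every $X_\xi$ is rationally connected.*
2. *A point of $\mathcal X_0(F)$ with trivial torsor lifts to a point of $X(F)$ with trivial torsor.*

*Proof.* (1) We may assume that $F$ is algebraically closed. Use descending induction on $j$. For $j=s$ we have $X_\xi\cong\mathrm{SL}_d$. An enlarging step changes nothing. In a lifting step, $\xi$ lifts to a point $\eta$, and $X_\eta\to X_\xi$ is a torsor under the finite kernel. In a choosing or moving step, $X_\xi$ maps smoothly onto a dense open subset of an affine space, with geometric fibres of the form $X_\eta$. In each case the claim follows.

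(2) Take the trivial lift at each lifting step, any general $\theta$ at each choosing step, and $z=0$ at each moving step. A general $\theta$ exists because $F$ is infinite. ∎

### 4.3. Arithmetic of towers

Let $F=\kappa((\pi))$, where $\kappa\supset k$ and $\mathrm{cd}(\Gamma_\kappa)\le1$. Call a torsor over $F$ under a finite group *mild* if the image of the inertia group is a $3$-group, possibly trivial.

**Lemma 4.2.** *In an admissible tower, suppose that $\mathcal X_j$ is produced by a choosing or moving step. Then every point of $\mathcal X_j(F)$ with mild torsor lifts to $X(F)$.*

*Proof.* The inertia subgroup of $\Gamma_F$ is $\prod_p\mathbb Z_p(1)$. A torsor is mild exactly when its homomorphism factors through
$$\Lambda=\Gamma_F\Big/\prod_{p\neq3}\mathbb Z_p(1).$$
The group $\Lambda$ is an extension of $\Gamma_\kappa$ by $\mathbb Z_3(1)$. Hence $\mathrm{cd}_p(\Lambda)\le1$ for all $p\ne3$.

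We lift the point one step at a time, keeping the torsor mild. Consider a lifting step. If the kernel has order prime to $3$, the obstruction to lifting the homomorphism from $\Lambda$ lies in a group $H^2(\Lambda,-)$ that vanishes. If there is a section, we compose with it.

An enlarging step preserves mildness. At a choosing step we take any general $\theta$, and at a moving step we take $z=0$. These choices leave the torsor unchanged. ∎

**Theorem 4.3.** *In an admissible tower, $X_\xi$ satisfies (BM) for every $j$ and every $\xi\in\mathcal X_j(k)$.*

*Proof.* Use descending induction on $j$. For $j=s$, the variety $X_\xi\cong\mathrm{SL}_d$ satisfies weak approximation.

Let $j<s$. It suffices to show that the morphisms $X_\eta\to X_\xi$ form a dense family, where $\eta\in\mathcal X_{j+1}(k)$ runs through the lifts of $\xi$. For an enlarging step there is nothing to prove.

*Lifting step.* Let $A$ be the abelian kernel. The torsor at $\xi$ is given by a homomorphism $\Gamma_k\to H_j$. Form the extension
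$$1\to A\to\mathcal E\to\Gamma_k\to1,\qquad \mathcal E=H_{j+1}\times_{H_j}\Gamma_k .$$
The universal lift gives a homomorphism $\pi_1(X_\xi)\to\mathcal E$ over $\Gamma_k$. The corresponding $A$-torsor over $(X_\xi)_{\bar k}$ is $\bar Y=X_{\bar\eta}$, where $\bar\eta$ is a lift of $\xi$ over $\bar k$.

By Lemma 4.1, $\bar Y$ is rationally connected, and in particular connected. So $\pi_1(X_\xi)\to\mathcal E$ is surjective, and $\bar Y$ is a finite descent type with $\mathrm{Aut}(\bar Y/X_\xi)\cong\mathcal E$.

Torsors of type $\bar Y$ correspond to conjugacy classes of sections of $\mathcal E\to\Gamma_k$. These correspond in turn to the lifts $\eta$ of $\xi$ over $k$, and the torsor attached to $\eta$ is $X_\eta$. Theorem 2.2 gives the density.

*Choosing or moving step.* The fibre of $\mathcal X_{j+1}$ above $\xi$ is a dense open subset $U$ of an affine space $\mathbb A^e_k$. The morphism $X_\xi\to U$ is smooth and surjective with rationally connected geometric fibres. Its fibres above $U(k)$ are the varieties $X_\eta$.

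By Proposition 2.3(a) and Lemma 4.2, it suffices to show that $\tau_{j+1}$ is mild at the tautological point of $U(F_{\mathfrak p})$, for each point $\mathfrak p$ of codimension one.

In a choosing step this torsor comes from $k$, so it is unramified.

In a moving step, the induced $H_j/M$-torsor comes from $k$, so inertia maps into $M=A_n^m$. The data $L,E,\theta$ are defined over $k$, and $L$ splits over $\bar k$. For each of its $m$ factors we get a cover $P/Q:\mathbb P^1_{\bar k}\to\mathbb P^1_{\bar k}$. The corresponding factor of $E_{\theta,z}^+\otimes\bar\kappa((\pi))$ is the fibre of this cover at a $\bar\kappa((\pi))$-point. Inertia acts on that fibre through a local monodromy group of the cover. By Lemma 3.1(1), such a group has exponent dividing $3$. So the torsor is mild. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *Let $(G,N)$ be admissible, and let $\mathcal X_0$ be a smooth $k$-variety with a $G/N$-torsor $\tau_0$. There is an admissible tower over $\mathcal X_0$, with last group $G$, whose total space $X$ has the following property. Let $v\nmid2$ be a finite place. Let $\tau$ be a $G$-torsor over $k_v$ whose induced $G/N$-torsor occurs at a point of $\mathcal X_0(k_v)$. Then $\tau$ occurs at a point of $X(k_v)$.*

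*Proof.* We build the tower along the series $(N_i)$. At each stage we prove the analogous property for the group $G/N_i$ and the last stack constructed. Suppose that this has been done for $G/N_i$. Put $H=G/N_{i+1}$ and $M=N_i/N_{i+1}$.

If $M$ is abelian, add one lifting step. The property is preserved, since this step classifies all lifts.

Suppose that $M=A_n^m$. Let $D$ be a Sylow $2$-subgroup of $S_n$, and let $H^\circ\subset H$ be the preimage of $D\wr S_m\subset W$. Since $D$ contains an odd permutation, $H^\circ\to H/M$ is surjective. Its kernel is the $2$-group $(D\cap A_n)^m$. Add the following steps:

- lifting steps from $H/M$ to $H^\circ$, along the derived series of this kernel;
- the enlarging step $H^\circ\subset H$;
- $n$ pairs, each consisting of a choosing step and a moving step.

To check the property, take an $H$-torsor over $k_v$, with algebras $(L,E)$, whose induced $H/M$-torsor occurs at a $k_v$-point of the previous stage. The algebra $L$ is a product of local fields of odd residue characteristic. Apply Proposition 3.2 over each factor. It shows that $E$ is obtained by $n$ moves from an $L$-algebra $E_0$ whose Galois group over each factor of $L$ is a $2$-group.

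These moves identify $\operatorname{Disc}(E_0/L)$ with $\operatorname{Disc}(E/L)$. Through this identification, $E_0$ defines an $H$-torsor $\tau'$ with the same induced $H/M$-torsor. The $n$ moves carry $\tau'$ to the given torsor.

It remains to see that $\tau'$ reduces to $H^\circ$. We have
$$H/H^\circ=W/(D\wr S_m)=(S_n/D)^m.$$
The twist of this set by $\tau'$ is the Weil restriction, from $L$ to $k_v$, of the twist of $S_n/D$ by $E_0$. It has a $k_v$-point by Sylow's theorem. So $\tau'$ reduces to $H^\circ$, and the property is preserved.

The resulting tower is admissible, by Definition 1.1(2) and because the additional lifting steps have $2$-groups as kernels. ∎

*Proof of Theorem A.* Apply Proposition 5.1 with $N=G$ and $\mathcal X_0=\operatorname{Spec}k$. By Lemma 4.1 and Theorem 4.3, the total space $X$ is rationally connected and satisfies (BM). It also has a rational point $x_0$ with trivial torsor. Take $T$ as in (2.1), containing the places above $2$ and $\infty$.

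Let $S$ and $(\varphi_v)$ be given. For each $g\in G$, add to $S$ a new place $v\notin T$, and let $\varphi_v$ be the unramified homomorphism sending Frobenius to $g$.

For $v\in S\setminus T$, Proposition 5.1 gives a point $x_v\in X(k_v)$ with torsor $\varphi_v$. At all other places put $x_v=x_0$. By (2.1), the family $(x_v)$ lies in $X(k_\Omega)^{\rm Br}$.

By (BM), there is a point $x\in X(k)$ close to $x_v$ for all $v\in S$. The isomorphism class of the torsor is locally constant on $X(k_v)$. So the homomorphism $\Gamma_k\to G$ attached to $x$ has the required restrictions. Its image meets every conjugacy class of $G$, and is therefore equal to $G$ by Jordan's lemma. ∎

## 6. Proof of Theorem B

Write $G/N=\prod_iS_{n_i}$ with $n_i\geq2$. By Theorem A we may assume that the product is non-empty. We work over $\mathbb Q$ until the last step.

Let $B$ be the affine space with coordinates $c_i$ and $a_{ij}$, for $1\le j<n_i$. Consider the monic polynomials
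$$f_i(x)=c_i+n_i\int_0^x\prod_{j=1}^{n_i-1}(w-a_{ij})\,dw .$$
Let $U\subset B\times\mathbb A^1$ be the complement of the hypersurfaces $t=f_i(a_{ij})$. Over $U$ the polynomials $f_i(x)-t$ are separable, so they define a $G/N$-torsor $\tau_0$.

The total space of $\tau_0$ is geometrically irreducible. To see this, replace the coordinates $c_i$ by $c_i-t$. The family becomes the product of $\mathbb A^1$ and the families for the separate indices $i$, so it suffices to treat one index. Every monic polynomial of degree $n_i$ over $\overline{\mathbb Q}$ occurs as $f_i$. Choose one with $n_i-1$ distinct critical values. The monodromy of $f_i(x)-t$ over the $t$-line is then transitive and generated by transpositions, so it is $S_{n_i}$.

Apply Proposition 5.1 with $\mathcal X_0=U$, and let $X$ be the total space.

**Step 1: $X$ satisfies (BM).** The morphism $X\to U$ is smooth and surjective with rationally connected geometric fibres. Its rational fibres satisfy (BM), by Theorem 4.3.

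For $b\in B(\mathbb Q)$, the complement of $U_b$ in $\mathbb A^1$ consists of the points $f_i(a_{ij})$, which are rational. By Proposition 2.3(b), the variety $X_b$ satisfies (BM).

The morphism $X\to B$ is smooth and surjective, and its geometric fibres are rationally connected. Condition (a) of Proposition 2.3 is vacuous for it. Hence $X$ is rationally connected and satisfies (BM).

**Step 2: a point of the Brauer–Manin set with trivial torsors.** Let $F=\mathbb Q((\varepsilon))$, and put
$$g_i(x)=\prod_{j=1}^{n_i}(x-\varepsilon^j).$$
The coefficient of $x^{n_i-j}$ in $g_i$ has valuation $j(j+1)/2$. For $j<n_i$, so does the coefficient of $x^{n_i-1-j}$ in $g_i'$. Every side of the Newton polygon of $g_i'$ therefore has horizontal length one, and $g_i'$ splits over $F$.

Take the roots of $g_i'$ for the $a_{ij}$, and put $c_i=g_i(0)$ and $t=0$. This is a point of $U(F)$ with $f_i=g_i$, so its torsor is trivial. By Lemma 4.1(2), the $G$-torsor $Y\to X$ has an $F$-point.

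Choose smooth compactifications $Y^c$ and $X^c$ such that $Y\to X$ extends to $Y^c\to X^c$. The $F$-point specializes to a point $y\in Y^c(\mathbb Q)$. For each place $v$, choose $y_v\in Y(\mathbb Q_v)$ close to $y$, and let $x_v$ be its image in $X$.

The torsor at each $x_v$ is trivial. The family $(x_v)$ is close to a rational point of $X^c$, so it lies in $X(\mathbb Q_\Omega)^{\rm Br}$ by (2.1).

**Step 3: surjectivity.** Let $k$ be the given number field, and let $S$ be the set of primes below the given finite places of $k$. Let $T$ be as in (2.1) for $X$.

Since $\tau_0$ is geometrically irreducible, the Lang–Weil estimates and Hensel's lemma give the following. For all large $p$, every unramified $G/N$-torsor over $\mathbb Q_p$ occurs at a point of $U(\mathbb Q_p)$. By Proposition 5.1, every unramified $G$-torsor over $\mathbb Q_p$ then occurs at a point of $X(\mathbb Q_p)$.

For each $g\in G$, choose a different such prime $p_g\notin S\cup T$ that splits completely in $k$. Replace $x_{p_g}$ by a point whose torsor is unramified with Frobenius $g$. The new family still lies in $X(\mathbb Q_\Omega)^{\rm Br}$.

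By Step 1, we can approximate this family by a rational point at the primes of $S$ and at the primes $p_g$. We obtain a homomorphism $\Gamma_{\mathbb Q}\to G$ that is trivial on the decomposition groups at $S$. Since each $p_g$ splits completely in $k$, the image of $\Gamma_k$ meets every conjugacy class of $G$. So $\Gamma_k\to G$ is surjective, and the given places split completely in the corresponding extension. ∎

## 7. Proof of Corollary C

In case 1, take a chief series of $G$ passing through the last term of the derived series. It satisfies Definition 1.1. In case 2, use the derived series of the solvable kernel. The action on the factor $A_n$ is inner, so $n=6$ is allowed. Theorem A applies in both cases. In case 3, apply Theorem B with $N$ the solvable kernel.

It remains to split the real places, for which we use a device due to Serre. For each involution $c\in G$, Shapiro's lemma gives a class in $H^2(G,\mathbb F_2[G/\langle c\rangle])$ with non-zero restriction to $\langle c\rangle$. The direct sum of these classes defines an extension $G'$ of $G$ by an elementary abelian $2$-group. In $G'$, no involution of $G$ lifts to an involution.

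The group $G'$ again satisfies the hypotheses of Theorem A or of Theorem B. Realize it with the given finite places split completely. Every complex conjugation then has trivial image in $G$. So the real places also split completely in the subextension with group $G$. ∎
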